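\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bE}{\mathbf E}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\tmix}{t^N_{\mathrm{mix}}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\erf}{erf}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Cutoff for the adjacent walk on the simplex at every bias}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The adjacent walk on the simplex moves $N-1$ ordered particles by redrawing each of them, at rate one, from a beta law on the gap between its neighbours. We prove a total variation cutoff, and locate it, for every sequence of biases $\lambda_N\in[0,1)$ and every value of the shape parameter. This covers a fixed bias, for which only pre-cutoff was known, and proves a conjecture of Labb\'e and Petit on biases of order $\log N/N$. At fixed bias the constant is determined by the quenched free energy of a directed polymer, and it is strictly smaller than the spectral upper bound. When $\lambda_N\le N^{-1+o(1)}$, which includes the symmetric case, we also obtain the cutoff profile.

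\medskip\noindent
{\bf MSC 2010 subject classifications}: Primary 60J25; Secondary 37A25, 60K37.\\
{\bf Keywords}: {\it Mixing time; Cutoff; Adjacent walk; Directed polymer.}
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A sequence of Markov chains has a \emph{cutoff} if its distance to equilibrium stays near $1$ up to some time and is near $0$ shortly afterwards; see \cite{LPW} for background. In one-dimensional conservative systems with a bias, the mechanism that sets this time depends on the strength of the bias, and the different regimes are usually treated by different methods. We study such a system on a continuous state space, and we obtain all of its regimes from a single estimate on the total variation distance.

\subsection{The model}

Fix $\alpha_1>0$. Given a bias $\lambda=\lambda_N\in[0,1)$, put
$$p=\frac{1+\lambda}2,\qquad q=\frac{1-\lambda}2,\qquad r=\frac pq,\qquad \alpha_k=\alpha_1r^{k-1}\quad(1\le k\le N).$$
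The state space is $S_N=\{0=x_0\le x_1\le\dots\le x_N=N\}$. Every site $k\in\{1,\dots,N-1\}$ carries an independent Poisson clock of rate one. When it rings, $x_k$ is replaced by $(1-\Theta)x_{k-1}+\Theta x_{k+1}$, where $\Theta$ is a fresh $\mathrm{Beta}(\alpha_k,\alpha_{k+1})$ variable, whose mean is $q$. The process is reversible for the measure $\pi_N$ under which the increments $(x_k-x_{k-1})/N$ are Dirichlet with parameters $\alpha_1,\dots,\alpha_N$. Writing $P^x_t$ for the law at time $t$ started from $x$, we set
$$d_N(t)=\sup_{x\in S_N}\|P_t^x-\pi_N\|_{\TV},\qquad \tmix(\eps)=\inf\{t\ge0: d_N(t)\le\eps\}.$$

\subsection{Existing results}

For $\lambda=0$ and $\alpha_1=1$, Randall and Winkler \cite{RW} showed that the mixing time has order $N^2\log N$. Caputo, Labb\'e and Lacoin \cite{CLL} proved cutoff at $\pi^{-2}N^2\log N$ for $\lambda=0$ and $\alpha_1\ge1$. Their proof needs log-concavity, and they conjectured that the result persists for $\alpha_1<1$. Their lower bound points to a window of order $N^2$, for which they had no matching upper bound.

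The biased model was introduced by Labb\'e and Petit \cite{LP}, again with $\alpha_1\ge1$. They proved cutoff at $4N/\lambda$ when $\log N/N\ll\lambda\ll1$. For fixed $\lambda\in(0,1)$ they obtained
\begin{equation}\label{eq:LP}
(1-o(1))\frac N\lambda\le\tmix(\eps)\le(1+o(1))\frac{N\log r}{1-\sqrt{1-\lambda^2}}.
\end{equation}
Let $\gamma=1-\sqrt{1-\lambda^2}\cos(\pi/N)$. Cutoff at $\log N/(2\gamma)$ for $\lambda\ll\log N/N$ is announced in \cite{LP} as forthcoming work of Petit; we do not rely on it. For $\lambda\sim a\log N/N$, cutoff at $\log N/(2\gamma)+4N/\lambda$ is conjectured in \cite{LP}, where it is also stated that the corresponding upper bound can be proved.

\subsection{Main results}

Our answer involves a directed polymer. Place independent rate one Poisson clocks on $\Z$. Given the clocks, let $\bE_i$ denote expectation for a walk $Y$ that starts at $i$ and moves to a uniformly chosen neighbour each time the clock at its position rings. Let $J_t$ be its number of jumps up to time $t$, and define
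\begin{equation}\label{eq:kappa}
\beta=\frac12\log\frac1{1-\lambda^2},\qquad Z_t=\bE_0\big[e^{-\beta J_t}\big],\qquad \kappa(\lambda)=-\lim_{t\to\infty}\frac1t\,\E\log Z_t .
\end{equation}
Here $\E$ averages over the clocks. The limit exists by Section \ref{sec:polymer}, and $\kappa(0)=0$.

\begin{thm}\label{th:main}
For every $\alpha_1>0$, every sequence $\lambda=\lambda_N\in[0,1)$ and every $\eps\in(0,1)$,
$$\tmix(\eps)\sim t_N:=\frac{N\log r+\frac12\log N}{\kappa(\lambda)+\frac{\pi^2}{2N^2}},\qquad N\to\infty.$$
\end{thm}

\begin{thm}\label{th:kappa}
For every $\lambda\in(0,1)$,
$$\kappa(\lambda)>1-\sqrt{1-\lambda^2}\qquad\text{and}\qquad \frac14\log\frac1{1-\lambda^2}\le\kappa(\lambda)\le\frac\lambda4\log r .$$
In particular $\kappa(\lambda)\sim\frac\lambda4\log r$, both as $\lambda\to0$ and as $\lambda\to1$.
\end{thm}

For fixed $\lambda\in(0,1)$ the cutoff is therefore at $N\log r/\kappa(\lambda)$, and neither bound in \eqref{eq:LP} is sharp. If $\lambda_N\to1$, at any speed, it is at $4N$. If $\lambda_N\to0$, then
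$$t_N\sim\frac{N\log r+\frac12\log N}{\gamma}.$$
This proves the conjecture of \cite{LP} and, for $\lambda=0$, the mixing time conjectured in \cite{CLL}.

For small biases we can say more. Let $A=\sum_k\alpha_k$ and $\nu_k=\alpha_k/A$. Let $R_t$ be the transition matrix of the walk on $\{1,\dots,N\}$ that jumps right at rate $p$ and left at rate $q$, jumps out of the segment being suppressed. Set
$$\sigma_N(t)^2=A\max_{1\le j\le N}\Big(\frac{R_{2t}(j,j)}{\nu_j}-1\Big).$$

\begin{thm}\label{th:profile}
If $\alpha_1>0$ and $\lambda\le N^{-1+o(1)}$, then
$$\lim_{N\to\infty}\ \sup_{t\ge0}\big|d_N(t)-\erf\big(\sigma_N(t)/\sqrt8\big)\big|=0 .$$
The cutoff window is thus $O(1/\gamma)$. For $\lambda=0$ and $s\in\R$,
$$d_N\Big(\frac{N^2}{\pi^2}(\log N+s)\Big)\longrightarrow\erf\Big(\frac{\sqrt{\alpha_1}}2\,e^{-s/2}\Big).$$
\end{thm}

Profiles of this shape are known for symmetric exclusion on the circle and on tori \cite{Lac,Chen}.

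\begin{rem}
We have no closed formula for $\kappa(\lambda)$ at a given $\lambda\in(0,1)$. We also do not determine the cutoff window outside the range of Theorem \ref{th:profile}.
\end{rem}

\subsubsection*{The upper bound}
We start from the hidden temperature representation of De Masi, Ferrari and Gabrielli \cite{DFG}; see also \cite{GRT}. From a vertex of the simplex, it writes the law at time $t$ as a mixture of normalised products of gamma laws. Jain and Mizgerd \cite{JM} used this to prove cutoff for Kac's walk started from a coordinate vector. A general starting point does not give such a mixture. We show that it gives instead the image of $\pi_N$ under a random map which is, in logarithmic coordinates, the gradient of a convex function. The total variation distance can then be read off a Jacobian, and total positivity reduces the a priori estimates to two vertices. No coalescing coupling is needed, and this removes the condition $\alpha_1\ge1$.

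\subsubsection*{The lower bound}
For a small bias, a second moment estimate shows that the hidden temperatures follow their mean. For a large bias, we use their description by a walk in a space-time random environment, as for the random average process \cite{BRS}. Mixing cannot occur until the probability that this walk has not been absorbed falls to about $r^{-N}$. The beta variables are almost deterministic away from the origin, but the clocks remain random, and this is where the polymer enters.

\medskip
Section \ref{sec:prop} sets up the representation and the total variation estimate. Section \ref{sec:weak} contains the second moment estimate. Section \ref{sec:polymer} studies the polymer and proves Theorem \ref{th:kappa}. The upper and lower bounds in Theorems \ref{th:main} and \ref{th:profile} are proved in Sections \ref{sec:upper} and \ref{sec:lower}.

\section{Some properties of the model}\label{sec:prop}

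We identify $x\in S_N$ with the probability vector $\eta_k=(x_k-x_{k-1})/N$. A ring at $k$ splits $\eta_k+\eta_{k+1}$ in proportions $\Theta$ and $1-\Theta$. The measure $\pi_N$ is the law of $(\Gamma_k/\sum_l\Gamma_l)_k$, where the $\Gamma_k$ are independent gamma variables with shapes $\alpha_k$ and scale one. For $f,f'\in\R^N$ we write
$$f\cdot f'=\sum_kf_kf'_k,\quad\langle f,f'\rangle=\sum_k\alpha_kf_kf_k',\quad\|f\|^2=\langle f,f\rangle,\quad\bar f=\nu\cdot f,\quad\Pi f=f-\bar f .$$
Then $\Pi$ is an orthogonal projection and $\|f\|_\infty\le\alpha_1^{-1/2}\|f\|$. We put $a_k=\alpha_k+\alpha_{k+1}$, so that a $\mathrm{Beta}(\alpha_k,\alpha_{k+1})$ variable has variance $pq/(a_k+1)$. Unless stated otherwise, the constants $c,C>0$ depend only on $\alpha_1$. We write w.h.p.\ for ``with probability tending to one as $N\to\infty$''.

\subsection{The hidden process}

Attach to each ring of clock $k$ an independent $\mathrm{Beta}(\alpha_k,\alpha_{k+1})$ \emph{mark} $B$. The \emph{hidden process} $\theta(t)\in\R^N$ evolves as follows: at such a ring, $\theta_k$ and $\theta_{k+1}$ are both replaced by $B\theta_k+(1-B)\theta_{k+1}$. Thus $\theta(t)=M(t)\theta(0)$ for a random stochastic matrix $M(t)$ with positive diagonal. The next lemma is the construction of \cite{DFG}, written in matrix form.

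\begin{lem}\label{lem:hidden}
Let $G(\cdot)$ be a stationary copy of the adjacent walk and $\eta(\cdot)$ any other copy. Drive them by the same clocks and variables $\Theta$, taken independent of $(G(0),\eta(0))$. The marks can be realised so that, for each $t$, $G(t)$ is independent of $M(t)$ and
\begin{equation}\label{eq:hidden}
G_j(0)=\sum_kG_k(t)M_{kj}(t),\qquad \eta_k(t)=G_k(t)\sum_jM_{kj}(t)\frac{\eta_j(0)}{G_j(0)} .
\end{equation}
\end{lem}

\begin{proof}
For a ring of clock $k$ at time $s$, take $B=G_k(s-)/(G_k(s-)+G_{k+1}(s-))$. The ratios $\eta_l/G_l$ then follow the hidden dynamics, and the row vector $G(s-)$ equals $G(s)$ times the matrix of this update. This gives \eqref{eq:hidden}.

Now condition on the clocks, and suppose that $G(s-)$ has law $\pi_N$ and is independent of the earlier marks. By the beta-gamma algebra, $B$ is $\mathrm{Beta}(\alpha_k,\alpha_{k+1})$, and it is independent of the earlier marks together with the vector obtained from $G(s-)$ by merging coordinates $k$ and $k+1$. The configuration $G(s)$ is a function of this merged vector and of a fresh $\Theta$. So it has law $\pi_N$ and is independent of all the marks so far. We conclude by induction on the rings.
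\end{proof}

With $e_j$ the $j$-th basis vector, we normalise the columns of $M(t)$ by
$$\theta^j(t)=M(t)e_j/\nu_j,\qquad v^j(t)=\Pi\theta^j(t)/\bar\theta^j(t).$$
For a probability vector $\eta$, a family $v=(v^j)_j$ with $\bar v^j=0$ and $v^j\ge-1$, and $g$ in the open simplex, define
$$\Phi^{\eta,v}(g)=\sum_j\eta_j\phi^j(g),\qquad\phi^j_k(g)=\frac{g_k(1+v^j_k)}{1+g\cdot v^j}.$$
Let $\pi^{\eta,v}$ be the image of $\pi_N$ under $\Phi^{\eta,v}$. Substituting the first identity of \eqref{eq:hidden} into the second gives
\begin{equation}\label{eq:mixture}
P_t^\eta=\E\big[\pi^{\eta,v(t)}\big].
\end{equation}

\begin{lem}\label{lem:tight}
The variables $\nu_j/G_j(t)$ and $1/\bar\theta^j(t)$ are tight, uniformly in $N,\lambda,j,t$.
\end{lem}

\begin{proof}
The variable $G_j(t)/\nu_j$ is distributed as $(\Gamma_j/\alpha_j)/(\sum_l\Gamma_l/A)$. The denominator has mean one, and Chernoff's bound gives $\P(\Gamma_j\le y\alpha_j)\le(ey)^{\alpha_1}$ for $y\le1/e$. This proves the first claim. Next, $G(t)\cdot\theta^j(t)=G_j(0)/\nu_j$ has conditional mean $\bar\theta^j(t)$ given $M(t)$. By Markov's inequality, $\P(\bar\theta^j(t)\le\delta^2)\le\P(G_j(0)\le\delta\nu_j)+\delta$.
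\end{proof}

\subsection{A change of variables}

\begin{prop}\label{prop:TV}
Fix $C_0>0$ and a sequence $\eps_N\to0$. Uniformly over $\lambda$, over $\eta$, and over families $v$ with $\bar v^j=0$, $\|v^j\|\le C_0$ and $\|v^j\|_\infty\le\eps_N$ for all $j$,
$$\|\pi^{\eta,v}-\pi_N\|_{\TV}=\erf\big(\|w\|/\sqrt8\big)+o(1),\qquad\text{where }w=\sum_j\eta_jv^j .$$
\end{prop}

\begin{proof}
It suffices to consider a sequence of data along which $\|w\|$ tends to some $\sigma\in[0,C_0]$. Write $\Phi=\Phi^{\eta,v}$.

\emph{The density.} Use the coordinates $y_k=\log(g_k/g_N)$, $k<N$, and put $y_N=0$. Then $(\Phi_k)_{k<N}$ is the gradient of
$$F(y)=\sum_j\eta_j\log\sum_{k=1}^Ne^{y_k}(1+v_k^j).$$
For a positive probability vector $\phi$, let $H(\phi)=(\phi_k\mathbf 1_{k=l}-\phi_k\phi_l)_{k,l<N}$. This matrix is positive definite, its determinant is $\prod_{k\le N}\phi_k$, and its inverse is $(\phi_k^{-1}\mathbf 1_{k=l}+\phi_N^{-1})_{k,l<N}$. The Jacobian matrix of $y\mapsto(g_k)_{k<N}$ is $H(g)$, and
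\begin{equation}\label{eq:hess}
\nabla^2F=\sum_j\eta_jH(\phi^j)=H(\Phi)-\sum_j\eta_j\big((\phi^j_k-\Phi_k)(\phi^j_l-\Phi_l)\big)_{k,l<N}.
\end{equation}
So $F$ is strictly convex and $\Phi$ is a diffeomorphism onto its image. The logarithm of $d\pi^{\eta,v}/d\pi_N$ at the point $\Phi(g)$ is therefore
$$\ell(g)=-\sum_k\alpha_k\log\frac{\Phi_k(g)}{g_k}-\log\frac{\det\nabla^2F}{\det H(\Phi)} .$$
With $G$ of law $\pi_N$, this gives $\|\pi^{\eta,v}-\pi_N\|_{\TV}=\E[(1-e^{-\ell(G)})_+]$.

By \eqref{eq:hess}, the eigenvalues of $I-H(\Phi)^{-1}\nabla^2F$ lie in $[0,1)$, and their sum is
$$\sum_j\eta_j\sum_{k\le N}\frac{(\phi^j_k-\Phi_k)^2}{\Phi_k}=O(\eps_N^2),$$
because $\phi^j_k=g_k(1+O(\eps_N))$. Hence the second term of $\ell$ is $O(\eps_N^2)$.

\emph{Expansion of the first term.} Put $s_j=G\cdot v^j$. Then $|s_j|\le\eps_N$ and $\E s_j^2=\|v^j\|^2/(A(A+1))\le C_0^2/A^2$. The vector $f_k=\Phi_k(G)/G_k-1$ satisfies $\|f\|_\infty=O(\eps_N)$ and
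$$f-w=-\sum_j\eta_j\frac{s_j(1+v^j)}{1+s_j},\qquad\sum_k\alpha_kf_k=-A\,G\cdot w+A\sum_j\eta_j\frac{s_j^2}{1+s_j}.$$
For large $N$ we get $\E\|f-w\|\le2C_0(\sqrt A+C_0)/A$, and the last term on the right has mean at most $2C_0^2/A$. Both bounds vanish since $A\ge\alpha_1N$. Therefore
$$\ell(G)=A\,G\cdot w+\tfrac12\|w\|^2+o(1)\quad\text{in probability.}$$
Since $\bar w=0$, the variable $A\,G\cdot w$ is distributed as $(A/\sum_l\Gamma_l)\sum_k(\Gamma_k-\alpha_k)w_k$. The prefactor tends to $1$. The sum has variance $\|w\|^2$, and its cumulant of order $n\ge3$ is $(n-1)!\sum_k\alpha_kw_k^n=O(\eps_N^{n-2})$. So $\ell(G)$ converges in law to a Gaussian variable $\ell_\infty$ with mean $\sigma^2/2$ and variance $\sigma^2$. Finally $\E[(1-e^{-\ell_\infty})_+]=\erf(\sigma/\sqrt8)$.
\end{proof}

\subsection{Reduction to the extreme columns}

\begin{lem}\label{lem:TP}
There is a universal constant $C$ such that, whenever $\|v^1(t)\|_\infty$ and $\|v^N(t)\|_\infty$ are at most $1/2$,
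$$\max_j\|v^j(t)\|\le C\big(\|v^1(t)\|+\|v^N(t)\|\big),$$
and the same inequality holds for the norm $\|\cdot\|_\infty$.
\end{lem}

\begin{proof}
The matrix of a single update has non-negative $2\times2$ minors. By the Cauchy--Binet formula, so does $M=M(t)$. For $k<l$ we thus have $M_{k1}M_{lj}\ge M_{kj}M_{l1}$ and $M_{kj}M_{lN}\ge M_{kN}M_{lj}$. Columns $1$ and $N$ are positive by assumption, and $M_{jj}>0$. It follows that column $j$ is positive and that
$$\frac{1+v^N_k}{1+v^N_l}\le\frac{1+v^j_k}{1+v^j_l}\le\frac{1+v^1_k}{1+v^1_l},\qquad k<l.$$
These ratios lie in $[1/3,3]$, so $1+v^j\le3$. Taking logarithms gives
$$|v^j_k-v^j_l|\le6\big(|v^1_k-v^1_l|+|v^N_k-v^N_l|\big).$$
To conclude, note that if $\bar f=0$ then $\|f\|^2=\frac1{2A}\sum_{k,l}\alpha_k\alpha_l(f_k-f_l)^2$ and $\|f\|_\infty\le\max_{k,l}|f_k-f_l|$.
\end{proof}

\subsection{A walk in the environment of clocks and marks}

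Given the clocks and marks, let $P^\omega_i$ be the law of a walk $Y$ on $\{0,\dots,N\}$ started at $i\in\{1,\dots,N-1\}$ and absorbed at $0$ and $N$. When the clock at its position rings with mark $B$, it moves right with probability $B$ and left otherwise. At a ring at $k$, both $P^\omega_i(Y\ge k)$ and $P^\omega_i(Y\ge k+1)$ become $P^\omega_i(Y\ge k+1)+BP^\omega_i(Y=k)$. This is the hidden dynamics, so
\begin{equation}\label{eq:dual}
\sum_{j\le i}M_{kj}(t)=P^\omega_i(Y_t\ge k).
\end{equation}
Since $e^{-\beta}=2\sqrt{pq}$, if every mark is replaced by its mean $q$ then a path from $i$ to $y$ with $J$ jumps has probability
\begin{equation}\label{eq:weight}
2^{-J}e^{-\beta J}r^{(i-y)/2}.
\end{equation}

\section{The hidden process under a small bias}\label{sec:weak}

In this section $\lambda\le N^{-1+o(1)}$, $N$ is large, and all estimates are uniform in $j$.

\subsection{The mean}

Averaging the update rule gives $\E M(t)=R_t$. This semigroup is self-adjoint for $\langle\cdot,\cdot\rangle$, with Dirichlet form
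$$\mathcal E(\theta)=pq\sum_{k<N}a_k(\theta_k-\theta_{k+1})^2=\sum_{k<N}(\sqrt p\,y_k-\sqrt q\,y_{k+1})^2,\qquad y_k=\sqrt{\alpha_k}\,\theta_k .$$
Write the last sum as $|Vy|^2$. The $(N-1)\times(N-1)$ matrix $VV^\top$ is tridiagonal, with $1$ on the diagonal and $-\sqrt{pq}$ next to it, so its eigenvectors are sines. Applying $V^\top$ to them, we obtain an orthonormal basis of $\{\bar f=0\}$ satisfying $R_t\psi^n=e^{-\gamma_nt}\psi^n$ for $1\le n<N$:
$$\gamma_n=1-\sqrt{1-\lambda^2}\cos\frac{n\pi}N,\qquad\psi^n_k=\sqrt{\frac2{N\gamma_n\alpha_k}}\Big(\sqrt p\sin\frac{kn\pi}N-\sqrt q\sin\frac{(k-1)n\pi}N\Big).$$
Because $|\sqrt p\,e^{\mathrm in\pi/N}-\sqrt q|^2=\gamma_n$, we have $\sqrt{\alpha_k}\psi^n_k=\sqrt{2/N}\sin(kn\pi/N+\varphi_n)$ for some phase $\varphi_n$. Hence
\begin{equation}\label{eq:psi}
\alpha_k(\psi^n_k)^2\le\frac2N,\qquad|\psi_i^n-\psi_j^n|\le n|i-j|N^{-3/2+o(1)} .
\end{equation}
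Moreover $\gamma_1=\gamma=N^{-2+o(1)}$, $\gamma_n\le n^2N^{-2+o(1)}$ and $\gamma_n-\gamma\ge(n-1)^2/N^2$. The last bound gives
\begin{equation}\label{eq:K}
K(s):=\frac1N\sum_{n=1}^{N-1}e^{-2(\gamma_n-\gamma)s}\le\frac1N+\frac1{\sqrt s}.
\end{equation}
Define
$$u^j(t)=R_t\Pi\theta^j(0)=A\sum_{n\ge1}e^{-\gamma_nt}\psi^n_j\,\psi^n .$$
Then $\sigma_N(t)=\max_j\|u^j(t)\|$ and
\begin{equation}\label{eq:unorm}
\|u^j(t)\|^2=A^2\sum_{n\ge1}e^{-2\gamma_nt}(\psi_j^n)^2\le CA^2e^{-2\gamma t}K(t).
\end{equation}
We also have $(\psi^1_1)^2=N^{-1+o(1)}$ and $A=r^NN^{1+o(1)}$. So, for $t=N^{2+o(1)}$,
\begin{equation}\label{eq:sigma}
\sigma_N(t)^2=A^2e^{-2\gamma t}N^{-1+o(1)}=r^{2N}e^{-2\gamma t}N^{1+o(1)} .
\end{equation}
Let $t'_N=(N\log r+\frac12\log N)/\gamma$, which is $N^{2+o(1)}$. For $\delta\in(0,1)$, \eqref{eq:sigma} shows that
\begin{equation}\label{eq:sigmacut}
\sigma_N((1-\delta)t_N')\to\infty,\qquad\sigma_N((1+\delta)t_N')\to0.
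\end{equation}

Call a sequence of times $t=t(N)$ \emph{critical} if $\sigma_N(t)$ has a limit in $(0,\infty)$. Such a sequence satisfies $t\sim t_N'$ and $Ae^{-\gamma t}=N^{1/2+o(1)}$. Put $h=N^{19/10}$. For critical $t$ and $|t'-t|\le2h$ we have
$$|e^{-\gamma_nt'}-e^{-\gamma_nt}|\le n^2N^{-1/10+o(1)}e^{-\gamma_n(t-2h)},\qquad\sum_nn^4e^{-(\gamma_n-\gamma)(t-2h)}=N^{o(1)}.$$
Together with \eqref{eq:psi}, this yields, for $|i-j|\le N^{2/3}$ and $|t'-t|\le2h$,
\begin{equation}\label{eq:ureg}
\|u^i(t')-u^j(t)\|\le N^{-1/10+o(1)},\qquad\|u^j(t)\|_\infty\le N^{-1/2+o(1)} .
\end{equation}

\subsection{Concentration}

Averaging over a short time interval spares us pointwise bounds on the Dirichlet form.

\begin{prop}\label{prop:conc}
Let $t$ be critical. Let $\tau$ be independent of the process and uniform either on $[t-h,t]$ or on $[t,t+h]$. Then for every $\delta>0$,
$$\max_j\P\big(\|v^j(\tau)-u^j(t)\|>\delta\big)\longrightarrow0 .$$
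\end{prop}

\begin{proof}
Write $\theta=\theta^j$, $g_k=\theta_k-\theta_{k+1}$, $U(s)=\E\|\Pi\theta(s)\|^2$ and $D(s)=\E\,\mathcal E(\theta(s))$. A ring at $k$ with mark $B$ has the following effects.
\begin{itemize}
\item It changes $\bar\theta$ by $a_kg_k(B-q)/A$.
\item It changes $\|\theta\|^2$ by $a_kg_k^2(\Var B-pq)=-pq\,a_k^2g_k^2/(a_k+1)$ on average.
\item It changes $\langle\psi^n,\theta\rangle$ by at most $|g_k|(\alpha_k|\psi^n_k|+\alpha_{k+1}|\psi^n_{k+1}|)\le2|g_k|\sqrt{a_k/N}$ in absolute value.
\end{itemize}
By the first point, $\bar\theta$ is a martingale. As $\|\Pi\theta\|^2=\|\theta\|^2-A\bar\theta^2$, the first two points give, for $s\le s'$,
\begin{equation}\label{eq:diss}
U'\le-cD,\qquad\E\big(\bar\theta(s')-\bar\theta(s)\big)^2\le A^{-2}\int_s^{s'}D\le CA^{-2}U(s).
\end{equation}
Let $\xi(s,s')=\Pi\theta(s')-R_{s'-s}\Pi\theta(s)$. It is centred given the past at time $s$, so
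\begin{equation}\label{eq:pyth}
U(s')=\E\|R_{s'-s}\Pi\theta(s)\|^2+\E\|\xi(s,s')\|^2 .
\end{equation}
The third point bounds the brackets of the martingales $e^{\gamma_ns}\langle\psi^n,\theta(s)\rangle$. Summing over $n$,
\begin{equation}\label{eq:mild}
\E\|\xi(s,s')\|^2\le C\int_s^{s'}e^{-2\gamma(s'-y)}K(s'-y)D(y)\,dy .
\end{equation}

\emph{Step 1: short times.} Let $s_0=\sqrt N$. We have $U(0)\le A^2/\alpha_j$, so $\int_0^\infty D\le CA^2$. Use \eqref{eq:pyth} and \eqref{eq:mild} with $s=0$, together with \eqref{eq:unorm}, and integrate over $s'\in[0,s_0]$. Since $U$ is non-increasing,
$$s_0U(s_0)\le\int_0^{s_0}U\le CA^2\int_0^{s_0}K\le CA^2\sqrt{s_0}.$$
Hence $U(s_0)\le CA^2N^{-1/4}$.

\emph{Step 2: long times.} Let $t_1=t+h$, and set
$$I_D=\int_{s_0}^{t_1}e^{2\gamma s}D(s)\,ds,\qquad I_U=\int_{s_0}^{t_1}e^{2\gamma s}U(s)\,ds.$$
By \eqref{eq:K}, $\int_0^{t_1}K\le N^{1+o(1)}$. So \eqref{eq:mild} gives
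\begin{equation}\label{eq:young}
\int_{s_0}^{t_1}e^{2\gamma s}\,\E\|\xi(s_0,s)\|^2ds\le N^{1+o(1)}I_D .
\end{equation}
Since $\|R_s\Pi f\|\le e^{-\gamma s}\|\Pi f\|$, \eqref{eq:pyth} then yields $I_U\le2t_1U(s_0)+N^{1+o(1)}I_D$. In the other direction, integrating $U'\le-cD$ by parts gives $cI_D\le2U(s_0)+2\gamma I_U$. As $\gamma=N^{-2+o(1)}$ and $\gamma t_1=N^{o(1)}$, the two inequalities imply $I_D\le N^{o(1)}U(s_0)$. Returning to \eqref{eq:young},
$$\E\|\xi(s_0,\tau)\|^2\le h^{-1}A^2e^{-2\gamma(t-h)}N^{3/4+o(1)}=N^{-3/20+o(1)} .$$

\emph{Step 3: conclusion.} Each end of the support of $\theta$ advances by one site at rate at most one. So w.h.p.\ $\theta(s_0)$ is supported within distance $N^{2/3}$ of $j$. In that case \eqref{eq:ureg} gives
$$R_{\tau-s_0}\Pi\theta(s_0)=\sum_i\nu_i\theta_i(s_0)\,u^i(\tau-s_0)=\bar\theta(s_0)\big(u^j(t)+o(1)\big),$$
where the error is measured in $\|\cdot\|$. Consequently
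$$v^j(\tau)=\frac{\bar\theta(s_0)}{\bar\theta(\tau)}\big(u^j(t)+o(1)\big)+\frac{\xi(s_0,\tau)}{\bar\theta(\tau)} .$$
By \eqref{eq:diss} and Step 1, $\bar\theta(\tau)-\bar\theta(s_0)\to0$ in $L^2$. By Lemma \ref{lem:tight}, $1/\bar\theta(\tau)$ is tight. Since $\|u^j(t)\|$ is bounded, Step 2 completes the proof.
\end{proof}

\section{The polymer}\label{sec:polymer}

In this section $\lambda\in(0,1)$. Let $J_t^-$ and $J^+_t$ be the smallest and largest numbers of jumps of a path from $0$ during $[0,t]$, given the clocks. A prescribed sequence of $n$ steps takes a time equal to a sum of $n$ independent exponential variables. Therefore $\P(J_t^+\ge n)\le2^n\P(\mathrm{Poisson}(t)\ge n)$. In particular $J_t^+$ has all moments and $\E J_t^+=O(t)$. Keeping only a minimising path for the right-hand inequality,
\begin{equation}\label{eq:sandwich}
\beta J_t^-\le-\log Z_t\le(\beta+\log2)J_t^- .
\end{equation}

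The ratio $Z_{s+t}/Z_s$ is an average of copies of $Z_t$, with weights that depend only on the clocks before time $s$. By Jensen's inequality, $t\mapsto-\E\log Z_t$ is subadditive. So the limit in \eqref{eq:kappa} exists, and
\begin{equation}\label{eq:fekete}
\E\log Z_t\le-\kappa t\qquad\text{for all }t\ge0.
\end{equation}
Averaged over the clocks, $J_t$ is Poisson with mean $t$. Two more applications of Jensen's inequality give
\begin{equation}\label{eq:jensen}
(1-e^{-\beta})\,t\le-\E\log Z_t\le\beta t .
\end{equation}

\subsection{Concentration}

\begin{lem}\label{lem:var}
For all $t\ge0$, $\Var(\log Z_t)\le t(\log r)^2$.
\end{lem}

\begin{proof}
Let $z_k(s)$ be the partition function of paths that start at $k$ at time $s$ and stop at time $t$. Then $z(t)\equiv1$. As $s$ decreases through a ring at $k$, $z_k$ is replaced by $\sqrt{pq}\,(z_{k-1}+z_{k+1})$. This rule preserves the property that all the ratios $z_{l+1}/z_l$ lie in $[r^{-1/2},r^{1/2}]$. Indeed, if $z_{k+1}/z_{k-1}\in[1/r,r]$, then the new value of $z_k/z_{k\pm1}$ lies between $\sqrt{pq}\,(1+1/r)=r^{-1/2}$ and $\sqrt{pq}\,(1+r)=r^{1/2}$. Induction on the rings is legitimate, since clocks that are silent during $[0,t]$ cut $\Z$ into finite pieces.

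An extra ring at $(k,s)$ therefore multiplies $z_k(s)$ by a factor in $[2q,2p]=[1-\lambda,1+\lambda]$. Let $m_{k,s}=\bE_0[e^{-\beta J_t};Y_s=k]/Z_t$. The extra ring multiplies $Z_t$ by a factor in $[1-\lambda m_{k,s},1+\lambda m_{k,s}]$. It thus changes $\log Z_t$ by at most
$$-\log(1-\lambda m_{k,s})\le-m_{k,s}\log(1-\lambda)\le m_{k,s}\log r.$$
The Poincar\'e inequality for Poisson processes \cite[Theorem 18.7]{LaPe} bounds the variance of a square integrable functional by the integral, against the intensity, of the mean squared change caused by one extra point. Since $\sum_km_{k,s}^2\le1$, the result follows.
\end{proof}

\subsection{Proof of Theorem \ref{th:kappa}}\label{sub:kappa}

\emph{Comparison with exclusion.} Let $(\zeta_k)_{k\in\Z}$ be a two-sided simple random walk with $\zeta_0=0$, independent of the clocks. Put $\zeta^*=\max_{|k|\le J_t^+}|\zeta_k|$, so that $\E\zeta^*=O(\sqrt t)$. Fix $p'\in[0,1]$ and read the clocks backwards from time $t$ to time $0$. At a ring at $k$ with $\zeta_{k-1}=\zeta_{k+1}$, set $\zeta_k$ to $\zeta_{k-1}+1$ with probability $p'$ and to $\zeta_{k-1}-1$ otherwise. At other rings do nothing. The increments of $\zeta$ perform an exclusion process, for which the Bernoulli$(1/2)$ product measure is invariant \cite[Chapter VIII]{Lig}. Local minima and local maxima each have probability $1/4$ at all times. So the final height $\zeta'$ at the origin has mean $(2p'-1)t/2$.

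For $p'=1$ the rule reads $\zeta_k\to1+\min(\zeta_{k-1},\zeta_{k+1})$. Hence $|\zeta'-J_t^-|\le\zeta^*$, and $\E J^-_t/t\to1/2$. By \eqref{eq:sandwich},
\begin{equation}\label{eq:half}
\frac\beta2\le\kappa\le\frac{\beta+\log2}2 .
\end{equation}
For $p'=p$ we use the exponential transform of G\"artner \cite{Gar}. Whether or not $\zeta_{k-1}=\zeta_{k+1}$, the mean of $r^{-\zeta_k/2}$ after a ring at $k$ is $\sqrt{pq}\,(r^{-\zeta_{k-1}/2}+r^{-\zeta_{k+1}/2})$. Given the clocks and the initial heights, the mean of $r^{-\zeta'/2}$ is therefore $\bE_0[e^{-\beta J_t}r^{-\zeta_{Y_t}/2}]\le r^{\zeta^*/2}Z_t$. Jensen's inequality gives $\E\log Z_t\ge-\frac12(\lambda t/2+\E\zeta^*)\log r$. Thus $\kappa\le\frac\lambda4\log r$.

\emph{The strict inequality.} We adapt the fractional moment argument of \cite{CSY,CV}; see \cite{YZ} for the analogous statement on walks in discrete space-time environments. Constants may depend on $\lambda$ here. Put $b=1-e^{-\beta}=1-\sqrt{1-\lambda^2}$ and
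$$W_s(y)=e^{bs}\bE_0[e^{-\beta J_s};Y_s=y],\qquad W_s=\sum_yW_s(y),\qquad\mu_s(y)=W_s(y)/W_s.$$
Then $\E W_s(y)=\P(\tilde Y_s=y)$, where $\tilde Y$ is a simple random walk with jump rate $e^{-\beta}$. A ring at $k$ multiplies $W_s$ by $1-b\mu_s(k)$. Since $\sqrt{1-x}\le1-x/2-x^2/8$, the function $f(s)=\E\sqrt{W_s}$ satisfies
$$f'(s)\le-\frac{b^2}8\,\E\Big[\sqrt{W_s}\sum_k\mu_s(k)^2\Big].$$
Fix a large $t$, and let $n=\lceil t^{2/3}\rceil$ and $\Lambda=\{|y|>n\}$. By Cauchy--Schwarz, $\sum_k\mu_s(k)^2\ge(1-2\mu_s(\Lambda))/(2n+1)$. For $s\le t$,
$$\E\big[\sqrt{W_s}\,\mu_s(\Lambda)\big]\le\E\sqrt{W_s\mu_s(\Lambda)}\le\P(|\tilde Y_s|>n)^{1/2}\le Ce^{-ct^{1/3}}.$$
Gronwall's lemma gives $f(t)\le Ce^{-ct^{1/3}}$. Hence, for $t$ large enough,
$$\varrho:=\sum_y\E\sqrt{W_t(y)}\le(2t^2+1)f(t)+\sum_{|y|>t^2}\P(\tilde Y_t=y)^{1/2}<1 .$$
Decompose $W_{mt}$ according to the positions at times $t,2t,\dots,mt$. Subadditivity of the square root and independence give $\E\sqrt{W_{mt}}\le\varrho^m$. So $\E\log W_{mt}\le2m\log\varrho$, and $\kappa\ge b-2t^{-1}\log\varrho>b$. \qed

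\subsection{Uniformity in the bias}

\begin{lem}\label{lem:unif}
For every $\delta>0$ there is $T>0$ such that $-\E\log Z_T\le(1+\delta)\kappa T$ for all $\lambda\in(0,1)$.
\end{lem}

\begin{proof}
The quantity $Z_T^{1/\beta}$ is the $L^\beta$ norm of $e^{-J_T}$. So $c_T(\beta)=-\E\log Z_T/(\beta T)$ is non-increasing in $\beta$. By \eqref{eq:jensen} and \eqref{eq:sandwich}, it extends to $[0,\infty]$ with $c_T(0)=1$ and $c_T(\infty)=\E J_T^-/T$. As $T\to\infty$, it converges pointwise to $\kappa/\beta$, extended by $1$ at $0$ and by $1/2$ at $\infty$. This limit is continuous on $(0,\infty)$ because $\kappa$ is concave in $\beta$. It is continuous at the endpoints by \eqref{eq:jensen} and \eqref{eq:half}. Monotone functions that converge pointwise to a continuous function on a compact interval converge uniformly. Since $\kappa/\beta\ge1/2$, the lemma follows.
\end{proof}

\section{The upper bound}\label{sec:upper}

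\subsection{Small bias}

\begin{prop}\label{prop:upweak}
If $\lambda\le N^{-1+o(1)}$ and $t$ is critical, then $d_N(t)\le\erf(\sigma_N(t)/\sqrt8)+o(1)$.
\end{prop}

\begin{proof}
Let $\tau$ be uniform on $[t-h,t]$. The distance to equilibrium from any $\eta$ is non-increasing in time. So \eqref{eq:mixture} gives
$$\|P^\eta_t-\pi_N\|_{\TV}\le\E\|\pi^{\eta,v(\tau)}-\pi_N\|_{\TV}.$$
Apply Proposition \ref{prop:conc} with $j=1$ and $j=N$, the second bound of \eqref{eq:ureg}, and Lemma \ref{lem:TP}. They provide $C_0$ and $\eps_N\to0$ such that w.h.p.\ the family $v(\tau)$ satisfies the assumptions of Proposition \ref{prop:TV}. This event does not depend on $\eta$, and on it
$$\Big\|\sum_j\eta_jv^j(\tau)\Big\|\le\sigma_N(t)+\sum_j\eta_j\min\big(\|v^j(\tau)-u^j(t)\|,C_0\big).$$
By Proposition \ref{prop:conc}, the mean of the last sum vanishes uniformly in $\eta$. Proposition \ref{prop:TV} now gives the claim.
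\end{proof}

\subsection{Large bias}

Suppose that $\lambda\gg\log N/N$, and set $t_N^*=N\log r/\kappa$. Comparing power series in $\lambda$ shows that $\beta\ge\frac14\lambda\log r$. By Theorem \ref{th:kappa},
\begin{equation}\label{eq:tstar}
\frac{4N}\lambda\le t_N^*\le\frac{8N}\lambda=o(N^2),\qquad N\log r\gg\log N,\qquad t^*_N\sim t_N .
\end{equation}

\begin{prop}\label{prop:upstrong}
If $\lambda\gg\log N/N$, then $d_N((1+\delta)t_N^*)\to0$ for every $\delta>0$.
\end{prop}

\begin{proof}
Let $t=(1+\delta)t_N^*$, and let $(j,i)$ be $(1,1)$ or $(N,N-1)$. In both cases \eqref{eq:dual} gives $|M_{kj}(t)-M_{Nj}(t)|=P_i^\omega(k\le Y_t<N)$. Since $\Pi$ is an orthogonal projection that kills constants,
$$\|v^j(t)\|\le\frac{\Sigma}{\nu_j\bar\theta^j(t)},\qquad\text{where }\Sigma=\sum_k\sqrt{\alpha_k}\,P^\omega_i(k\le Y_t<N).$$
Extend the clocks to $\Z$. A path uses each mark at most once, so \eqref{eq:weight} yields
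$$\E[\Sigma\mid\text{clocks}]\le\sqrt{\alpha_1}\,Nr^{(i-1)/2}\,\bE_i[e^{-\beta J_t}].$$
The last factor has the law of $Z_t$. By \eqref{eq:fekete}, Lemma \ref{lem:var} and $\sqrt t=o(N)$, it is w.h.p.\ at most $r^{-(1+\delta/2)N}$. Also $\nu_j\ge r^{j-N}/N$, and $N-j+(i-1)/2\le N$. Markov's inequality and Lemma \ref{lem:tight} then show that w.h.p.
$$\|v^j(t)\|\le N^3r^{-\delta N/2},$$
and the right-hand side tends to $0$. By Lemma \ref{lem:TP}, $\max_j\|v^j(t)\|\to0$ in probability. We conclude with \eqref{eq:mixture} and Proposition \ref{prop:TV}.
\end{proof}

\section{The lower bound}\label{sec:lower}

\subsection{Small bias}

\begin{prop}\label{prop:lowweak}
If $\lambda\le N^{-1+o(1)}$ and $t$ is critical, then $d_N(t)\ge\erf(\sigma_N(t)/\sqrt8)-o(1)$.
\end{prop}

\begin{proof}
For $w\ge-1$ with $\bar w=0$, let $\pi^w$ be the law of the vector $((1+w_k)\Gamma_k)_k$ divided by its sum. Choose $j$ with $\|u^j(t)\|=\sigma_N(t)$, and let $\tau$ be uniform on $[t,t+h]$. By \eqref{eq:mixture}, the law $\E[\pi^{v^j(\tau)}]$ is obtained by running $P_t^{e_j}$ for an extra independent time. Its distance to $\pi_N$ is thus at most $d_N(t)$.

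Suppose that $\|w\|_\infty,\|w'\|_\infty\le1/2$, and put $y_k=(1+w_k)/(1+w_k')$. The relative entropy between the two underlying products of gamma laws is $\sum_k\alpha_k(y_k-1-\log y_k)\le C\|w-w'\|^2$. Pinsker's inequality gives $\|\pi^w-\pi^{w'}\|_{\TV}\le C\|w-w'\|$. By Proposition \ref{prop:conc} and \eqref{eq:ureg}, $\E[\pi^{v^j(\tau)}]$ is therefore within $o(1)$ of $\pi^{u^j(t)}$. It remains to apply Proposition \ref{prop:TV} to the family whose members all equal $u^j(t)$.
\end{proof}

\subsection{Large bias}

\begin{prop}\label{prop:lowstrong}
If $\lambda\gg\log N/N$, then $d_N((1-5\delta)t^*_N)\to1$ for every $\delta\in(0,1/5)$.
\end{prop}

\begin{proof}
Take $T$ from Lemma \ref{lem:unif}, and set
$$m=\lfloor(1-4\delta)t_N^*/T\rfloor,\qquad t=mT,\qquad L=\lfloor\delta N/3\rfloor.$$
By \eqref{eq:tstar}, $m\to\infty$, $m=o(L^2)$, and $t\ge(1-5\delta)t_N^*$ for large $N$. Let $\mathcal B$ be the event that $Y$ stays in $[L,3L]$ during $[0,t]$.

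\emph{Step 1: the confined polymer.} Given the clocks, define a law $\bQ$ on paths from $2L$, one time block at a time. On $((i-1)T,iT]$, given its past, the path follows the walk of \eqref{eq:kappa} reweighted by $e^{-\beta J^{(i)}}/Z^{(i)}$. Here $J^{(i)}$ is the number of jumps in the block, and $Z^{(i)}$ is the partition function of the block started from $Y_{(i-1)T}$. Then
$$\bE_{2L}[e^{-\beta J_t};\mathcal B]=\bQ\Big[\prod_{i\le m}Z^{(i)};\mathcal B\Big].$$
Under $\P\otimes\bQ$, the clocks and the path in each block, seen from the starting point of the block, are i.i.d. In particular $Z^{(i)}$ has the law of $Z_T$, and the displacement over a block is symmetric. The largest displacement within a block is at most a copy of $J_T^+$, and so is $-\beta^{-1}\log Z^{(i)}$. The second moment of $J_T^+$ is finite and does not depend on $\lambda$.

Since $m=o(L^2)$, Kolmogorov's inequality and a union bound over the blocks give $\P\otimes\bQ(\mathcal B)\to1$. Since $\beta\le2\kappa$, Chebyshev's inequality and Lemma \ref{lem:unif} show that, with $\P\otimes\bQ$-probability tending to one,
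$$\prod_{i\le m}Z^{(i)}\ge e^{-(1+2\delta)\kappa t}\ge r^{-(1-2\delta)N}.$$
So w.h.p.\ the clocks are such that these two events hold together with $\bQ$-probability at least $1/2$. In that case
\begin{equation}\label{eq:confined}
\bE_{2L}[e^{-\beta J_t};\mathcal B]\ge\tfrac12r^{-(1-2\delta)N}.
\end{equation}

\emph{Step 2: the marks.} A mark $B$ at a site $k\ge L$ satisfies
$$\P(|B-q|>qN^{-4})\le\frac{N^8r}{a_k}\le\frac{N^8r^{1-L}}{\alpha_1}=o(N^{-3}).$$
W.h.p.\ the sites $1,\dots,N-1$ have at most $N^3$ rings in total during $[0,t]$. Hence w.h.p.\ all the marks in $[L,3L]\times[0,t]$ satisfy $B\ge q(1-N^{-4})$ and $1-B\ge p(1-N^{-4})$. Every path in $\mathcal B$ then has $P^\omega_{2L}$-probability at least half of \eqref{eq:weight}. With \eqref{eq:confined}, we get w.h.p.
\begin{equation}\label{eq:survive}
P^\omega_{2L}(Y_t\ge1)\ge\tfrac14r^{-L/2-(1-2\delta)N}.
\end{equation}

\emph{Step 3: a distinguishing event.} In Lemma \ref{lem:hidden}, take $\eta_k(0)=G_k(0)\mathbf 1_{k\le2L}/\Xi$, where $\Xi=\sum_{k\le2L}G_k(0)$. By \eqref{eq:hidden} and \eqref{eq:dual},
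$$\frac{\eta_1(t)}{\nu_1}=\frac{G_1(t)}{\nu_1}\cdot\frac{P^\omega_{2L}(Y_t\ge1)}{\Xi}.$$
We have $\E\,\Xi\le r^{2L-N}$ and $2\delta N-5L/2\ge\delta N$. By \eqref{eq:survive}, Markov's inequality and Lemma \ref{lem:tight}, w.h.p.\ $\eta_1(t)/\nu_1\ge r^{\delta N/2}$. Under $\pi_N$ the variable $\eta_1/\nu_1$ has mean one, so this event has probability at most $r^{-\delta N/2}\to0$. The law of $\eta(t)$ is a mixture of the laws $P_t^x$. Hence $d_N(t)\to1$.
\end{proof}

\subsection{Proof of Theorems \ref{th:main} and \ref{th:profile}}

\begin{proof}[Proof of Theorem \ref{th:profile}]
The function $\sigma_N$ is continuous and decreases to $0$, and $\sigma_N(0)\to\infty$. For each $y>0$, the times at which $\sigma_N=y$ form a critical sequence. At these times $d_N$ tends to $\erf(y/\sqrt8)$, by Propositions \ref{prop:upweak} and \ref{prop:lowweak}. Since $d_N$ is non-increasing with values in $[0,1]$, the convergence is uniform in time.

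By \eqref{eq:unorm}, $e^{\gamma t}\sigma_N(t)$ is non-increasing, which gives the bound on the window. If $\lambda=0$, then $A=\alpha_1N$ and $\psi_k^n=\sqrt{2/A}\,\cos((k-\frac12)n\pi/N)$. At $t=\pi^{-2}N^2(\log N+s)$ the term $n=1$ dominates the maximum over $j$ in \eqref{eq:unorm}. So $\sigma_N(t)^2\sim2Ae^{-2\gamma t}\to2\alpha_1e^{-s}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
By passing to subsequences, we may assume that $\lambda\le(\log N)^2/N$ for all $N$, or that $\lambda>(\log N)^2/N$ for all $N$. In the first case, Theorem \ref{th:profile} and \eqref{eq:sigmacut} give $\tmix(\eps)\sim t_N'$. Theorem \ref{th:kappa} gives $\gamma\sim\kappa(\lambda)+\pi^2/(2N^2)$, and so $t_N'\sim t_N$. In the second case, the result follows from Propositions \ref{prop:upstrong} and \ref{prop:lowstrong} together with \eqref{eq:tstar}.
\end{proof}

\end{document}
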